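\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{constr}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf A}
\renewcommand{\P}{\mathbf P}
\newcommand{\G}{\mathbf G}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\one}{\mathbf 1}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\et}{\mathrm{\acute et}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Daut}{\mathcal D^{\mathrm{aut}}}
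\newcommand{\FG}{\mathbf{FG}}
\newcommand{\FGa}{\mathbf{FG}^{\mathrm{aut}}}
\newcommand{\Mot}{\mathbf{Mot}}
\newcommand{\MS}{\mathbf{MS}}
\newcommand{\Sm}{\mathbf{Sm}}
\newcommand{\ul}[1]{\underline{#1}}
\newcommand{\uHom}{\ul{\mathrm{Hom}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hdg}{Hdg}
\DeclareMathOperator{\ev}{ev}

\title{Suslin rigidity at the characteristic and the motive of the affine line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $k$ be a perfect field of characteristic $p$. We give an algebraic description of the \'etale modules over motivic cohomology with $\Z/p^n$-coefficients in logarithmic motivic spectra over $k$. The compact ones are anti-equivalent to perfect $F$-gauges in \emph{automatic modules}, a form of linear algebra in which every matrix has an algebraic generating series. These \'etale modules also form the kernel of $\A^1$-localization. The result extends to smooth affine bases and does not use resolution of singularities. We apply it to compute the motive of $\A^1$, to classify the dualizable objects, and to construct a nonzero compact motive without crystalline cohomology.
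\end{abstract}

\maketitle

\section{Introduction}

The logarithmic theory of Binda--Park--{\O}stv{\ae}r \cite{BPO,BPOSH} and the motivic spectra of Annala--Hoyois--Iwasa \cite{AI,AHI} represent cohomologies which are not $\A^1$-invariant, such as Hodge and crystalline cohomology. Following work of Merici \cite{Mer} and Chen \cite{Chen}, Park has shown that the two stable categories agree: $\mathbf{logSH}(S)\simeq\MS_S$ \cite{Park}.

Much less is known about what these categories contain. Merici computed $\pi_0$ of the effective log motive of a smooth proper variety, and noted that the method breaks down for affine varieties, beginning with $\A^1$ \cite[Proposition 3.4, Remark 3.5]{Mer}. The motive of $\A^1$ was known to be very large, because it detects Witt vectors \cite[Remark 4.14]{Opd}. This is the essential case, since the reduced motive of $\A^1$ generates the tensor ideal which $\A^1$-localization destroys.

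Let $k$ be a perfect field of characteristic $p>0$. For finite coefficients prime to $p$ there is a complete answer. The reduced motive of $\A^1$ vanishes \cite{Bur,Chen}, and \'etale motives are complexes of Galois modules. The latter statement is Suslin rigidity \cite{SV,CD}, and its logarithmic form is proved in \cite{Chen}. For $\Lambda=\Z/p^n$, Voevodsky's \'etale motives are all zero, by the Artin--Schreier sequence. Without $\A^1$-invariance they are not zero, and in this paper we determine them.

Let $H$ be Voevodsky's motivic cohomology spectrum with coefficients in $\Lambda=\Z/p^n$. For $S$ smooth over $k$ we put
\[
\Mot(S)=\Mod_H(\MS_S)\simeq\Mod_H(\mathbf{logSH}(S)),
\]
and we let $\Mot_\et(S)\subseteq\Mot(S)$ consist of the objects satisfying \'etale hyperdescent. On the algebraic side, call a $W_n(k)$-linear map
\[
\beta\colon W_n(k)[x_1,\dots,x_d]\to W_n(k)[y_1,\dots,y_e]
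\]
\emph{automatic} if the series $\sum_a\beta(x^a)s^a$ is algebraic, in the sense that it lies in the henselization of $W_n(k)[y,s]$ along $(s)$. The name refers to Christol's theorem that algebraic series over a finite field are those produced by finite automata \cite{Chr}. Such maps can be composed, and an \emph{automatic module} is a linear presheaf on the resulting category. The definition of $F$-gauges \cite{Eke,FJ,Bha} makes sense in automatic modules and gives a symmetric monoidal $\infty$-category $\FGa$ (see Section \ref{sec:gauges}).

\begin{thm}\label{thm:main}
Let $k$ be a perfect field of characteristic $p$ and let $\Lambda=\Z/p^n$.
\begin{enumerate}
\item Crystalline cohomology with its Nygaard filtration lifts to a functor $X\mapsto\rho(X)$ from smooth $k$-schemes to commutative algebras in $\FGa$. It induces a symmetric monoidal anti-equivalence between the compact objects of $\Mot_\et(k)$ and the perfect automatic $F$-gauges.
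\item For $S$ smooth and affine over $k$, it induces a symmetric monoidal anti-equivalence between the compact objects of $\Mot_\et(S)$ and the compact $\rho(S)$-modules in $\FGa$.
\item For such $S$, the category $\Mot_\et(S)$ is compactly generated and equals the kernel of $\A^1$-localization on $\Mot(S)$.
\end{enumerate}
\end{thm}

Thus the theorem also describes the Nisnevich category $\Mot(k)$ up to its $\A^1$-invariant part. We have the following consequences. We write $R\{z\}$ for the henselization of $R[z]$ along $(z)$.

\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item Let $A\in\Mot(k)$ be the reduced motive of $\A^1$. For a smooth $k$-algebra $R$ and $i\geq0$, the spectrum $\map(M(\Spec R),A(i)[i])$ is concentrated in degree $0$, where it is
\[
\ker\bigl(W_n\Omega^{i+1}_{\log}(R\{z\})\to W_n\Omega^{i+1}_{\log}(R)\bigr).
\]
For $i=0$ this is $(1+zR\{z\})/p^n$, the group of algebraic big Witt vectors modulo $p^n$. If moreover $R=k=\F_p$ and $n=1$, it is the group of $p$-automatic sequences $(a_m)_{m\geq1}$ in $\F_p$ with $a_{pm}=a_m$.
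\item The dualizable objects of $\Mot_\et(k)$ are anti-equivalent to the ordinary perfect $F$-gauges over $k$ with coefficients in $\Lambda$. They form the thick subcategory generated by the Tate twists of the motive of one supersingular abelian surface.
\item There is a nonzero compact object of $\Mot(k)$ whose $\A^1$-localization is zero and whose crystalline, de Rham, Hodge and syntomic cohomology all vanish.
\end{enumerate}
\end{cor}

The expectation that crystalline data control the $p$-part of \'etale motives is due to Milne and Ramachandran \cite{MR}. Syntomic cohomology is represented in $\MS$ in \cite{Atiyah}, and Carmeli and Feng \cite{CF} relate its modules to $F$-gauges. Once a realization functor is given, its full faithfulness on smooth projective varieties follows formally from Atiyah duality \cite{Atiyah}. What we add is the treatment of open varieties and the essential surjectivity. Corollary \ref{cor:main}(3) shows that ordinary $F$-gauges cannot replace automatic ones.

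The proof starts from the observation that, for torsion \'etale coefficients, extension by zero already produces a motivic spectrum. By duality on $\P^1$, maps into the motive of $\A^1$ are then computed on the henselization of $\P^1$ at the missing point. This is where algebraic series enter. That automatic maps compose is a form of the theorem on diagonals of Furstenberg, Deligne and Denef--Lipshitz \cite{Fur,Del,DL}, and we prove it by Deligne's method. The definition of automatic modules as presheaves is modelled on solid modules \cite{CS}. An Artin--Schreier sequence reduces all motives to affine spaces, and a supersingular elliptic curve gives essential surjectivity.

We work throughout with $H$-modules and torsion coefficients. We make no claim about rational coefficients, or about the effective category of \cite{BPO} built from finite log correspondences.

\subsection*{Notation}
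We fix $k$ and $\Lambda$ as above. We write $W=W(k)$, $W_m=W/p^m$, and $\sigma$ for the Frobenius of $W$. Schemes are separated, and $\Sm_S$ consists of the smooth $S$-schemes of finite type. We write $\map$ for mapping spectra and $\uHom$ for internal Homs. In a stable $\infty$-category, tensor products and quotients are derived, and a set of objects \emph{generates} if its right orthogonal is zero. If the generators are compact, the thick subcategory they span consists of all compact objects.

\section{Recollections on motivic spectra}\label{sec:rec}

Let $S\in\Sm_k$. Consider symmetric sequences $(E_m)_{m\geq0}$ of Nisnevich sheaves of spectra on $\Sm_S$. A \emph{prespectrum} is a module over the free commutative algebra on the pointed $\P^1$, placed in level one. The category $\MS_S$ is the symmetric monoidal localization formed by the prespectra such that each $E_m$ sends smooth blow-up squares to cartesian squares and $E_m\simeq\Omega_{\P^1}E_{m+1}$; see \cite{AI,AHI,Atiyah}.

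It has the following universal property. Consider a symmetric monoidal functor from $\Sm_S$ to a stable presentably symmetric monoidal category. If it satisfies Nisnevich descent and smooth blow-up excision, and makes the pointed $\P^1$ invertible, then it extends uniquely to a symmetric monoidal left adjoint on $\MS_S$.

The functors $f_*$ are computed levelwise. For $f$ smooth, $f^*$ is levelwise restriction and has a left adjoint $f_\sharp$ satisfying the projection formula. These functors pass to $H$-modules. We write $M(X)\in\Mot(S)$ for the free $H$-module on $X\in\Sm_S$, so that $M(\P^1)=\one\oplus\one(1)[2]$. The objects $M(X)(i)$, $i\in\Z$, are compact generators.

\begin{thm}[{\cite[Theorem 1.1(i) and \S2]{Atiyah}}]\label{thm:duality}
Let $\pi\colon\P^N_S\to S$ be the projection. The $\MS_S$-linear Gysin transformation of the diagonal exhibits $\pi_\sharp\Sigma^{-\Omega_\pi}$ as the right adjoint of $\pi^*$.
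\end{thm}

As $H$ is oriented, we get $\pi_*\simeq\pi_\sharp(-N)[-2N]$ on $H$-modules. Take $N=1$ and $S=\Spec k$. By linearity, the unit of the adjunction is obtained by tensoring with a twist of a map $\eta\colon\one(1)[2]\to M(\P^1)$. This map is split injective, because $\pi$ has a section. So it is the inclusion of the reduced summand, up to a unit of $\Lambda$.

Let $z$ be a coordinate on $\P^1$, and let $j\colon\A^1\to\P^1$ be the complement of the point $z=0$. Put
\[
\cQ=\cofib(j_\sharp\one\to\one)\in\Mot(\P^1),\qquad Q=\pi_\sharp\cQ=M(\P^1)/M(\A^1).
\]
Let $A$ be the reduced motive of $\A^1$. Then $\eta$ induces a cofiber sequence
\begin{equation}\label{eq:Q}
\one(1)[2]\xrightarrow{\eta}Q\to A[1],
\end{equation}
which splits because $\Pic(\A^1)=0$.

We abbreviate $\nu(m)=W_n\Omega^m_{\log}$. We will use the following three results.

\begin{thm}[\cite{GL}]\label{thm:GL}
There are equivalences of Nisnevich sheaves $H_m\simeq\nu(m)[m]$, compatible with products.
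\end{thm}

\begin{thm}[{\cite[\S4]{CMM}}]\label{thm:CMM}
Let $(R,I)$ be a henselian pair with $R$ and $R/I$ ind-smooth over $k$. Then $H^1_\et(R,\Omega^m_{\log})\to H^1_\et(R/I,\Omega^m_{\log})$ is bijective, and the cohomology in higher degrees is zero.
\end{thm}

\begin{thm}[\cite{Gab}, {\cite[XII]{SGA}}]\label{thm:bc}
For bounded below complexes of torsion \'etale sheaves, derived pushforward along a proper map commutes with base change. For a henselian pair $(R,I)$, their cohomology on $\Spec R$ agrees with that of their restriction to $\Spec R/I$.
\end{thm}

\section{Automatic modules}\label{sec:aut}

In this section the rings $R$ are noetherian with $p$ nilpotent, and the $R$-modules $L$ are finitely generated. For variables $s=(s_1,\dots,s_d)$, let $R\{s\}$ be the henselization of $R[s]$ along $(s)$, and put $L\{s\}=L\otimes_RR\{s\}$. The standard properties of henselization give the following.
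\begin{enumerate}
\item[(a)] The ring $R\{s\}$ is noetherian and flat over $R$, and $L\{s\}\subseteq L[[s]]$. Hence $L\mapsto L\{s\}$ is exact, and $L'\{s\}=L\{s\}\cap L'[[s]]$ for every submodule $L'\subseteq L$.
\item[(b)] The subgroup $L\{s\}\subseteq L[[s]]$ is unchanged by restriction of scalars along a finite ring map.
\item[(c)] We have $R\{s\}\{s'\}=R\{s,s'\}$, and $R\mapsto R\{s\}$ commutes with filtered colimits.
\end{enumerate}

For a coherent sheaf $\cF$ on an $R$-scheme $X$ of finite type, let $\cF\{s\}$ be the \'etale sheaf on $X$ obtained as follows: take the coherent pullback of $\cF$ to $\A^d_X$, then its inverse image as an abelian sheaf along the zero section. The next lemma is also contained in the work of Devadas \cite{Dev}. Its first assertion fails in characteristic zero \cite{GKU}.

\begin{lemma}\label{lem:coh}
If $X$ is affine, then $R\Gamma_\et(X,\cF\{s\})=\cF(X)\{s\}$. If $X$ is proper over $R$, then $R\Gamma_\et(X,\cF\{s\})=R\Gamma(X,\cF)\otimes_RR\{s\}$.
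\end{lemma}

\begin{proof}
Coherent sheaves are torsion, so the first assertion is Theorem \ref{thm:bc} for the pair $(\cO(X)\{s\},(s))$. For $f\colon X\to\Spec R$ proper, the same theorem gives $R^if_*(\cF\{s\})=(R^if_*\cF)\{s\}$. Now apply the first assertion to $R^if_*\cF$.
\end{proof}

Let $L$ and $L'$ be modules over possibly different rings. An additive map $L\to L'$ is \emph{automatic} if, applied to coefficients, it sends $L\{s\}$ into $L'\{s\}$ for every $d$. Maps which are semilinear over a ring homomorphism are automatic. So are sums and composites of automatic maps.

\begin{lemma}\label{lem:ct}
The constant term map $R\{z\}[z^{-1}]\to R$ is automatic.
\end{lemma}

\begin{proof}
Let $T$ be an affine \'etale neighbourhood of $z=0$ in $\Spec R[z]$. Then $T$ and $\Spec R[z^{-1}]$ form a Nisnevich cover of $\P^1_R$. By Lemma \ref{lem:coh} we have $H^1_\et(\P^1_R,\cO\{s\})=0$. In the colimit over $T$, the Mayer--Vietoris sequence gives
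\[
R\{z\}[z^{-1}]\{s\}=R\{z\}\{s\}+R[z^{-1}]\{s\}.
\]
On each of $R\{z\}$ and $R[z^{-1}]$ the constant term is a ring homomorphism, hence automatic.
\end{proof}

\begin{prop}\label{prop:kernel}
Let $R$ be a $W_m$-algebra. A $W$-linear map $\beta\colon W_m[x_1,\dots,x_d]\to L$ is automatic if and only if $b(z)=\sum_a\beta(x^a)z^a$ lies in $L\{z_1,\dots,z_d\}$.
\end{prop}

\begin{proof}
If $\beta$ is automatic, apply it to $\prod_i(1-x_iz_i)^{-1}$. For the converse, write $b$ as an $R\{z\}$-linear combination of elements of $L$. This reduces us to $L=R$. Put $R_0=R$ and $R_i=R_{i-1}\{z_i\}[z_i^{-1}]$. By (c), $b$ defines an element of $R_d$. Then $\beta$ is the composite of the ring map $W_m[x]\to R_d$ given by $x_i\mapsto z_i^{-1}$, multiplication by $b$, and the constant term maps $R_d\to\dots\to R_0$. Each of these is automatic.
\end{proof}

\begin{constr}\label{con:aut}
Let $\cP$ be the $W$-linear category with objects $P_d$, $d\geq0$, in which a morphism $P_d\to P_e$ is a compatible system of automatic $W$-linear maps $W_m[x_1,\dots,x_d]\to W_m[y_1,\dots,y_e]$. By Proposition \ref{prop:kernel},
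\[
\Hom(P_d,P_e)=\varprojlim_mW_m[y_1,\dots,y_e]\{s_1,\dots,s_d\}.
\]
By (a), this module is flat over $W$, and its reduction modulo $p^m$ is the $m$-th term. The tensor product of linear maps multiplies generating series. So $\cP$ is symmetric monoidal, with $P_d\otimes P_e=P_{d+e}$.

An \emph{automatic module} is a $W$-linear presheaf on $\cP$. We let $\Daut$ be their derived $\infty$-category, with the Day convolution. The $P_d$ are compact generators, and $\uHom(P_d,G)(P_e)=G(P_{d+e})$. Applying $\sigma$ to the coefficients of matrices gives a symmetric monoidal autoequivalence $\sigma_*$ of $\Daut$.
\end{constr}

A module $L$ over a $W_m$-algebra defines an automatic module $\ul L$, where
\[
\ul L(P_d)=L\{s_1,\dots,s_d\}
\]
is the group of automatic $W$-linear maps $W_m[x_1,\dots,x_d]\to L$. For example $\ul{W_m[x_1,\dots,x_d]}=P_d/p^m$. An automatic map $L\to L'$ induces $\ul L\to\ul{L'}$ if it is $W$-linear, and $\ul L\to\sigma_*\ul{L'}$ if it is $\sigma$-linear. Multiplication of series in disjoint variables turns algebras into algebras. Since a series is determined by its coefficients, a map of automatic modules with target $\ul L$ is determined by its value on $P_0$.

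\begin{lemma}\label{lem:kunneth}
If $L$ and $L'$ are projective modules over smooth $k$-algebras, then $\ul L\otimes_{\ul k}\ul{L'}\to\ul{L\otimes_kL'}$ is an equivalence in $\Daut$.
\end{lemma}

\begin{proof}
A connected smooth $k$-algebra is finite and flat over a polynomial ring, by Noether normalization. By (b) we may therefore assume that $L$ and $L'$ are projective over polynomial rings, and then that they are free of rank one. This case is $P_d\otimes P_e=P_{d+e}$.
\end{proof}

\section{The automatic \texorpdfstring{$F$}{F}-gauge of a smooth scheme}\label{sec:gauges}

Let $B=W[u,t]/(ut-p)$, graded by $\deg u=1$ and $\deg t=-1$. A \emph{gauge} is a graded $B$-module $G=\bigoplus G^i$ in $\Daut$. We put
\[
G\{m\}^i=G^{i+m},\qquad G^{\infty}=G[u^{-1}]^0,\qquad G^{-\infty}=G[t^{-1}]^0.
\]
An \emph{$F$-gauge} is a gauge with an equivalence $G^\infty\simeq\sigma_*G^{-\infty}$. We let $\FGa$ be the symmetric monoidal $\infty$-category of $\Lambda$-modules in $F$-gauges. From now on gauges are modules over $B/p^n$, unless they are called integral. Colimits and tensor products in $\FGa$ are computed on gauges, and
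\begin{equation}\label{eq:map}
\map_{\FGa}(G,G')=\fib\bigl(\map_{B/p^n}(G,G')\to\map_{W_n}(G^\infty,\sigma_*G'^{-\infty})\bigr).
\end{equation}
In particular a gauge with $G^{\pm\infty}=0$ is an $F$-gauge in a unique way, and maps to or from it are just maps of gauges.

An $F$-gauge is \emph{perfect} if its gauge lies in the thick subcategory generated by the $P_d\otimes B/p^n\{i\}$. Perfect objects are compact by \eqref{eq:map}. For $G$ perfect, the internal Hom of gauges $\uHom(G,G')$ commutes with base change along maps of graded rings out of $B/p^n$, as one checks on the generators. It is therefore an $F$-gauge, and it is the internal Hom in $\FGa$.

The same definition with $\mathcal D(W)$ in place of $\Daut$ gives the category $\FG$ of ordinary $F$-gauges with coefficients in $\Lambda$. The functor $\iota=-\otimes_WP_0\colon\FG\to\FGa$ is fully faithful. Its right adjoint $\ev$ is evaluation at $P_0$. Both are symmetric monoidal, the latter because $\ev(P_d/p^n)=W_n[x_1,\dots,x_d]$.

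The \emph{Hodge fiber} of a gauge is the graded $\ul k$-module $\Hdg(G)=G\otimes_{B/p^n}k$. We let $K=k\otimes_BB/p^n$, which is the Koszul complex of $(u,t)$ on $B/p^n$. We call $G$ \emph{bounded below} if $G/t$ vanishes in all sufficiently negative degrees of the grading. This property is preserved by twists, cofibers, tensor products, and $\uHom(G,-)$ for $G$ perfect.

\begin{lemma}\label{lem:nak}
Let $G$ be a bounded below gauge with $\Hdg(G)=0$. If $G$ is an $F$-gauge, or if $G^{-\infty}=0$, then $G=0$.
\end{lemma}

\begin{proof}
The complex $K$ has two homology groups, both equal to $k$, so $G\otimes K=0$. Thus $u$ is invertible on $G/t$, and boundedness gives $G/t=0$. So $t$ is invertible on $G$, and $G^i=G^{-\infty}$ for all $i$. Moreover $u=pt^{-1}$ is nilpotent, so $G^\infty=0$. Under either hypothesis $G^{-\infty}=0$.
\end{proof}

We use the following facts on the de Rham--Witt complex of a smooth $k$-algebra $R$ \cite[I]{Ill}. Multiplication by $p$ induces an injection $W_m\Omega_R\to W_{m+1}\Omega_R$ with image $pW_{m+1}\Omega_R$. The map $W_m\Omega^\bullet_R/pW_m\Omega^\bullet_R\to\Omega^\bullet_R$ is a quasi-isomorphism. Finally $d^{-1}(pW\Omega_R)=FW\Omega_R$, and $F$ lifts the inverse Cartier operator.

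\begin{constr}\label{con:rho}
The ring $W_m(R)$ is of finite type over $W_m$, and each $W_m\Omega^q_R$ is a finite module over it. Restriction and $F$ are semilinear. The map $V$ is linear after restricting scalars along $F$, and $d$ is linear after restricting scalars along $W_m(\mathrm{Frob}^m)$. These last two ring maps are finite, so all four operators are automatic. We obtain a commutative differential graded algebra in automatic modules
\[
\cW^\bullet=\varprojlim_m\ul{W_m\Omega_R^\bullet},\qquad\cW^\bullet(P_d)\subseteq W\Omega^\bullet_R[[s]],
\]
with operators $F$ and $V$.

Apply (a) to the injections $W_m\Omega_R\to W_{m+1}\Omega_R$. We see first that a series $y\in W\Omega_R[[s]]$ lies in $\cW$ as soon as $py$ does. If $x\in\cW$ and $dx\in p\cW$, then $x=Fy$ for such a series $y$, and $py=Vx$. Hence $d^{-1}(p\cW)=F\cW$. We see also that $\cW^\bullet/p$ is the limit of the complexes $\ul{W_m\Omega^\bullet_R/pW_m\Omega^\bullet_R}$. The transition maps are surjective quasi-isomorphisms, by (a) and (b). Therefore
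\begin{equation}\label{eq:dR}
\cW^\bullet/p\simeq\ul{\Omega^\bullet_R}.
\end{equation}

Let $\varphi$ be $p^qF$ on $\cW^q$, and put $\cN^i=\varphi^{-1}(p^i\cW^\bullet)$, with $\cN^i=\cW^\bullet$ for $i\leq0$. This is the Nygaard filtration: in degree $q<i$ it is $p^{i-q-1}V\cW^q$, and in degree $q\geq i$ it is $\cW^q$. Let $t$ act by the inclusions and $u$ by $p$. Then $\cN=\bigoplus\cN^i$ is a commutative algebra in integral gauges. The maps $\varphi/p^i\colon\cN^i\to\sigma_*\cW^\bullet$ are multiplicative and compatible with $u$, and they are bijective in degrees $q<i$. So they make $\cN$ an algebra in integral $F$-gauges. Since $d^{-1}(p\cW)=F\cW$ and $F^{-1}(p\cW)=V\cW$, they also induce
\begin{equation}\label{eq:gr}
\cN^i/\cN^{i+1}\cong\sigma_*\tau^{\leq i}(\cW^\bullet/p)\simeq\sigma_*\tau^{\leq i}\ul{\Omega^\bullet_R}.
\end{equation}
We define $\rho(\Spec R)=\cN\otimes_{\Z}\Lambda$, a commutative algebra in $\FGa$.
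\end{constr}

\begin{prop}\label{prop:rho}
The functor $\rho$ extends to an \'etale sheaf on $\Sm_k$ with bounded below values, and it satisfies smooth blow-up excision. Moreover:
\begin{enumerate}
\item For $X$ affine, $\Hdg\rho(X)\simeq\bigoplus_q\ul{\Omega^q_X}[-q]$ as algebras, with the $q$-th summand in degree $q$ of the grading.
\item For $S$ smooth affine and $X,Y\in\Sm_S$, we have $\rho(X)\otimes_{\rho(S)}\rho(Y)\simeq\rho(X\times_SY)$.
\item The object $\ev\rho(X)$ is the usual $F$-gauge of $X$ modulo $p^n$. If $X$ is proper, then $\iota\ev\rho(X)\simeq\rho(X)$. In particular $\rho(\P^1)=\one\oplus\one\{-1\}[-2]$.
\item The object $\rho(\A^1)$ is perfect.
\end{enumerate}
\end{prop}

\begin{proof}
By \eqref{eq:dR}, \eqref{eq:gr} and the Cartier isomorphism, each $\cN^i/p^n$ is functorially a finite extension of shifts of Frobenius twists of the $\ul{\Omega^q}$. Descent therefore follows from the affine case of Lemma \ref{lem:coh}. The value on any $X$ is a finite limit of values on affines, so $\rho(X)/t$ vanishes in negative degrees. The proper case of Lemma \ref{lem:coh} gives (3). It also reduces blow-up excision over an affine scheme to the same property for Hodge cohomology \cite{Gros}.

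(1) The projections $\cN^i\to\ul{\Omega^i}[-i]$ are maps of complexes. They are multiplicative and kill the images of $u$ and $t$. So they define an algebra map out of $\Hdg\rho(X)=\cN/(u,t)$. Under \eqref{eq:gr}, $u$ becomes the inclusion $\tau^{\leq i-1}\to\tau^{\leq i}$. On its cofiber our map is the Cartier isomorphism.

(2) We may assume that $X$ and $Y$ are affine. For $S=\Spec k$, combine (1) with Lemmas \ref{lem:kunneth} and \ref{lem:nak}. In general the left side is then a colimit of the objects $\rho(X\times S^m\times Y)$, so it is bounded below. Its Hodge fiber is
\[
\ul{\Omega^*_{X\times Y}}\otimes_{\ul{\Omega^*_{S\times S}}}\ul{\Omega^*_S}.
\]
Resolve $\Omega^*_S$ by finite free graded $\Omega^*_{S\times S}$-modules. As $\Omega^*_{X\times Y}$ is flat over $\Omega^*_{S\times S}$, the base change of this resolution resolves $\Omega^*_{X\times_SY}$. By (a), both resolutions remain exact after applying $L\mapsto\ul L$. We conclude by Lemma \ref{lem:nak}.

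(4) The derivation $\partial_x$ is an endomorphism of $P_1$. The maps $f\mapsto f([x])$ and $f\mapsto f([x])\,d[x]$ are automatic. They define a map of gauges
\[
\fib\bigl(P_1\otimes B/p^n\xrightarrow{\ \partial_x\otimes t\ }P_1\otimes B/p^n\{-1\}\bigr)\to\rho(\A^1).
\]
It is an equivalence on Hodge fibers by (1), and on $(-)^{-\infty}$ by \eqref{eq:dR}. Apply Lemma \ref{lem:nak} to its cofiber.
\end{proof}

Fix a supersingular elliptic curve over $\F_p$, and let $\mathsf E$ be its base change to $k$. The next lemma is a form of the well-known presence of dominoes in the cohomology of supersingular abelian surfaces \cite{Ill,Eke}.

\begin{lemma}\label{lem:K}
The object $K$ lies in the thick subcategory generated by the twists of $\rho(\mathsf E\times\mathsf E)$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:rho}(3) we may compute with ordinary $F$-gauges, and we first do so integrally. Let $D=H^1_{\mathrm{crys}}(\mathsf E/W)$. Choose a map $\mathsf E\to\P^1$ of degree prime to $p$. The cofiber of the induced map of $F$-gauges is $G[-1]$, where
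\[
G^i=D\quad(i\leq0),\qquad G^i=p^{i-1}\ker\bigl(D\to H^1(\mathsf E,\cO)\bigr)\quad(i\geq1).
\]
Let $\varpi$ be the $W$-linear action on $D$ of the Frobenius endomorphism of the curve. Its determinant is $p$. By supersingularity, its trace is divisible by $p$ and it kills $H^1(\mathsf E,\cO)$. Comparing lengths gives $G^1=\varpi D$ and $\varpi^2D=pD$.

Hence $G/\varpi$ is one-dimensional in each degree. The map $t$ is bijective between degrees $\leq0$, the map $u$ is bijective between degrees $\geq1$, and all other structure maps are zero. As a gauge,
\[
G/\varpi\cong B/u\oplus(B/t)\{-1\}.
\]
Its tensor square has $(B/(u,t))\{-1\}$ as a summand. By \eqref{eq:map}, after reduction modulo $p^n$ this is a summand in $F$-gauges, and it is $K\{-1\}$. The tensor square is built from twists of $\one$, $\rho(\mathsf E)$ and $\rho(\mathsf E\times\mathsf E)$, and the first two are retracts of the third.
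\end{proof}

Let $\mathcal T\subseteq\FGa$ be the thick subcategory generated by all $\rho(X)\{i\}$. It is closed under tensor products.

\begin{prop}\label{prop:gen}
The subcategory $\mathcal T$ generates $\FGa$. The objects $\one$ and $K\{i\}$, $i\in\Z$, generate $\FG$.
\end{prop}

\begin{proof}
Let $G'$ be right orthogonal to $\mathcal T$. By Proposition \ref{prop:rho}(1), $K\otimes P_d$ is a summand of $K\otimes\rho(\A^d)$, which lies in $\mathcal T$ by Lemma \ref{lem:K}. Since $K$ is self-dual up to a shift, we get $G'\otimes K=0$. As $ut$ is nilpotent, it follows that $G'\simeq G'[u^{-1}]\times G'[t^{-1}]$ as a gauge. Now \eqref{eq:map} gives, for every $F$-gauge $G$,
\[
\map_{\FGa}(G,G')\simeq\map_{W_n}(G^{-\infty},G'^{-\infty}).
\]
Take for $G$ the cofiber of $p$ on $\rho(\A^d)$. By \eqref{eq:dR}, $G^{-\infty}=\ul{\Omega^\bullet_{\A^d}}\otimes_\Z\Lambda$. The ring $k[x_1^p,\dots,x_d^p]$ is a summand of the de Rham complex, linearly over itself. So $(P_d/p)\otimes_\Z\Lambda$ is a summand of $G^{-\infty}$. Therefore $p$ is invertible on the $\Lambda$-module $G'^{-\infty}(P_d)$, which must vanish. Thus $G'^{\pm\infty}=0$, and $G'=0$. The same argument with $d=0$ applies to $\FG$.
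\end{proof}

\begin{constr}\label{con:r}
By Proposition \ref{prop:rho} and the universal property, $\rho$ extends to a symmetric monoidal functor $r^*\colon\MS_k\to\Ind(\mathcal T^\op)$ with a right adjoint $r_*$. Let $H^\et=r_*\one$, a commutative algebra. Its levels are
\[
H^\et_m(X)=\map_{\FGa}(\one,\rho(X)\{m\}[2m])\simeq R\Gamma_\et(X,\nu(m))[m].
\]
Indeed, by \eqref{eq:map} the middle term is a shift of the fiber of $\varphi/p^m-1$ on the usual Nygaard filtration modulo $p^n$. This fiber is identified in \cite[\S8.1]{BMS} by the inclusion of logarithmic forms, which respects products.

Base change along the counit $r^*H^\et\to\one$ gives a symmetric monoidal functor
\[
r\colon\Mod_{H^\et}(\MS_k)\to\Ind(\mathcal T^\op).
\]
We regard its restriction to compact objects as a contravariant functor to $\mathcal T$. By the definition of $H^\et$, it induces an equivalence on all mapping spectra with target $\one$.
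\end{constr}

\begin{lemma}\label{lem:H}
There is a map of commutative algebras $H\to H^\et$ which is \'etale sheafification in each level.
\end{lemma}

\begin{proof}
A commutative algebra in prespectra is a commutative algebra in symmetric sequences, together with a map from the pointed $\P^1$ to its first level. Give symmetric sequences the $t$-structure whose connective objects have $m$-connective $m$-th level. It is compatible with the tensor product. So the connective cover $H'$ of $H^\et$ is a commutative algebra, with levels the Nisnevich sheaves $\nu(m)[m]$. The class of $\P^1$ lifts to a generator of $H^1_{\mathrm{Nis}}(\P^1,\nu(1))=\Lambda$.

By Theorem \ref{thm:GL}, both $H$ and $H'$ lie in the heart. They are therefore determined by their sheaves of graded rings and the actions of the symmetric groups. Both rings are $\bigoplus\nu(m)$. This ring is \'etale locally generated in degree one, which determines the actions. Hence $H\simeq H'$, and rescaling degree one by a unit of $\Lambda$ matches the classes of $\P^1$.
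\end{proof}

\section{A computation of motives by extension by zero}\label{sec:ext}

We call $E\in\Mot(S)$ \emph{admissible} if each level $E_m$ satisfies \'etale descent and has homotopy groups bounded above. On the small \'etale site of any $Y\in\Sm_S$, each level is then a bounded below complex of sheaves of $\Lambda$-modules. The object $H^\et$ is admissible. Admissibility is preserved by cofibers, twists, pushforwards and smooth pullbacks.

\begin{lemma}\label{lem:j}
Let $e\colon U\to S$ be an open immersion and let $E\in\Mot(U)$ be admissible. Then $e_\sharp E$ is admissible. On the small \'etale site of each $Y\in\Sm_S$, its levels are the extensions by zero of those of $E$.
\end{lemma}

\begin{proof}
On prespectra, the left adjoint $e_!$ of restriction is levelwise Nisnevich extension by zero. It agrees with \'etale extension by zero. This is checked on Nisnevich stalks, using that the \'etale cohomology of a henselian local ring is that of its closed point. It remains to show that $e_!E$ lies in $\MS_S$, for then it is $e_\sharp E$.

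Fix $Y\in\Sm_S$. Blow-up excision for a center in $Y$, or the $\Omega_{\P^1}$-condition on $Y$, says that the total fiber of a finite diagram is zero. The terms of this diagram are of the form $(e_!E)_m(Y')$ with $Y'$ proper over $Y$. By base change, the total fiber defines a sheaf on the small Nisnevich site of $Y$. This sheaf vanishes over $U$, because $E$ is a motivic spectrum. At a point not over $U$, the stalk of every term vanishes by Theorem \ref{thm:bc}. Hence the sheaf is zero.
\end{proof}

\begin{remark}\label{rem:adm}
Let $e\colon U\to\P^N_S$ be open and let $E\in\Mot(S)$ be admissible. Theorem \ref{thm:duality} gives
\[
E\otimes M(U)\simeq\pi_*e_\sharp e^*\pi^*E(N)[2N].
\]
So $E\otimes M(U)$ is admissible, and it is computed by \'etale cohomology with compact support along $U$.
\end{remark}

Let $X=\Spec R$ be smooth over $k$. Let $T$ run through the affine \'etale neighbourhoods of $X\times\{z=0\}$ in $X\times\P^1$, so that $\varinjlim\cO(T)=R\{z\}$. Excision and the graph of $T\to\P^1$ give maps, natural in $T$,
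\[
\delta_T\colon M(X)(1)[2]\xrightarrow{1\otimes\eta}M(X)\otimes Q\simeq M(T)/M(T-X)\to M(T)\otimes Q.
\]

\begin{prop}\label{prop:local}
For $E\in\Mot(k)$ admissible, $\alpha\mapsto(\alpha\otimes1)\circ\delta_T$ is an equivalence
\[
\varinjlim_T\map(M(T),E)\xrightarrow{\ \sim\ }\map(M(X)(1)[2],E\otimes Q).
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:j}, $\map(\pi^*M(X),\pi^*E\otimes\cQ)$ is the \'etale cohomology of the inverse image of $E_0|_{X\times\P^1}$ on $X\times\{z=0\}$. By Theorem \ref{thm:bc} for $(R\{z\},(z))$, this is the left side. Explicitly, write $M_{\P^1}(T)$ for the motive of $T$ over $\P^1$. Then $\alpha$ corresponds to the composite
\[
\pi^*M(X)\to\pi^*M(X)\otimes\cQ\xleftarrow{\sim}M_{\P^1}(T)\otimes\cQ\to\pi^*M(T)\otimes\cQ\xrightarrow{\alpha}\pi^*E\otimes\cQ.
\]
By Theorem \ref{thm:duality}, applying $\pi_\sharp$ and precomposing with $\eta$ identifies this mapping spectrum with the right side. It takes the displayed composite to $(\alpha\otimes1)\circ\delta_T$.
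\end{proof}

In the rest of this section $S$ is smooth and affine over $k$.

\begin{lemma}\label{lem:opens}
The category $\Mot(S)$ is generated by the twists of the motives of principal open subsets of affine spaces over $S$.
\end{lemma}

\begin{proof}
By Zariski descent it suffices to obtain $M(X)$ for $X$ affine with $\Omega^1_{X/S}$ free. Embed $X$ in $\A^N_S$. The conormal module is stably free, so after increasing $N$ it is free, say of rank $c$. Since $X$ is smooth and affine, an \'etale neighbourhood $X'$ of $X$ in $\A^N_S$ retracts onto $X$ \cite{Elk}. The retraction and lifts of a basis of the conormal module give a map $X'\to X\times\A^c$. After shrinking $X'$, this is an \'etale neighbourhood of the zero section. By excision,
\[
M(\A^N_S)/M(\A^N_S-X)\simeq M(X)\otimes Q^{\otimes c}.
\]
By \eqref{eq:Q}, this object has $M(X)(c)[2c]$ as a retract. Finally, $\A^N_S-X$ is a finite union of principal opens.
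\end{proof}

We put $M_\et(X)=M(X)\otimes_HH^\et$.

\begin{prop}\label{prop:etale}
\leavevmode
\begin{enumerate}
\item The $H$-algebra $H^\et$ is idempotent, and $\Mot_\et(S)=\Mod_{H^\et}(\MS_S)$.
\item This subcategory of $\Mot(S)$ is the kernel of $\A^1$-localization.
\item It is generated by the compact objects $M_\et(\A^d_S)(i)$, with $d\geq0$ and $i\in\Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $C$ be the cofiber of $H\to H^\et$. Its $m$-th level is a shift of the Nisnevich sheaf associated with $H^1_\et(-,\nu(m))$.

(1) Schemes of finite type over $k$ have \'etale $p$-cohomological dimension at most their dimension plus one \cite[X, \S5]{SGA}. So $\Mot_\et(S)$ is closed under colimits in $\Mot(S)$. By Remark \ref{rem:adm} and Lemma \ref{lem:opens}, it contains every $H^\et$-module.

The levels of $C$ are \'etale locally zero. By the bar resolution, $C$ is a colimit of free $H$-modules on \'etale locally zero symmetric sequences. Hence $\map(C,E')=0$ for $E'\in\Mot_\et(S)$. Replacing $E'$ by $\uHom(E,E')$ gives $\map(E\otimes C,E')=0$ for every $E$. Thus $E\to E\otimes_HH^\et$ is the localization onto $\Mot_\et(S)$, which proves (1).

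(2) The kernel is the localizing ideal generated by $A$. By (1) it suffices to show, over $k$, that $A\otimes C=0$ and $L_{\A^1}H^\et=0$.

Let $i$ be the inclusion of the point $z=0$ in $\P^1$. By Theorem \ref{thm:CMM} and induction on $n$, the levels of $\fib(\pi^*C\to i_*C)$ have zero Nisnevich stalks at all points over $z=0$. This fiber is therefore the levelwise extension by zero of $j^*\pi^*C$. It is a motivic spectrum, so it equals $j_\sharp j^*\pi^*C$. Hence $\pi^*C\otimes\cQ\simeq i_*C$. The composite $C\to\pi_*\pi^*C\to\pi_*i_*C$ is an equivalence, and by Theorem \ref{thm:duality} it is a twist of $1\otimes\eta\colon C(1)[2]\to C\otimes Q$. Now \eqref{eq:Q} gives $A\otimes C=0$.

By the Artin--Schreier sequence, $H^\et_0=R\Gamma_\et(-,\Lambda)$ is a finite extension of shifts of the $\A^1$-contractible sheaf $\G_a$. So its map to the zeroth level of $L_{\A^1}H^\et$ is zero. The ring $L_{\A^1}H^\et$ then has $1=0$.

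(3) Let $\mathcal L$ be the localizing subcategory generated by these objects. Let $S'=\A^N_S$, and let $e\colon U\to S'$ be the open set where a function $h$ is invertible. By Lemma \ref{lem:opens} it suffices to show $M_\et(U)\in\mathcal L$. On $\Sm_{S'}$ there is an exact sequence of \'etale sheaves
\[
0\to e_!\F_p\to\G_a\xrightarrow{\ y\mapsto y-h^{p-1}y^p\ }\G_a\to0,
\]
a basic instance of the Riemann--Hilbert correspondence of \cite{BL}. Indeed, on a strictly henselian local ring the last map is surjective with kernel $h^{-1}\F_p$ if $h$ is a unit, and it is bijective otherwise.

By (1), $M_\et$ extends to a colimit preserving functor $\mu$ from \'etale hypersheaves of spectra on $\Sm_{S'}$ to $\Mot_\et(S)$. The iterated bar construction writes the Eilenberg--MacLane sheaf $\G_a$ as an iterated colimit of shifts of suspension spectra of affine spaces. So $\mu(\G_a)\in\mathcal L$, and therefore
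\[
\F_p\otimes_{\mathbb S}M_\et(U)=\mu(e_!\F_p)\in\mathcal L.
\]
By extensions, $\Lambda\otimes_{\mathbb S}M_\et(U)\in\mathcal L$. The category is $\Lambda$-linear, so $M_\et(U)$ is a retract of this object.
\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}\label{sec:proof}

From now on $\one$, $Q$ and $\delta_T$ also denote their images in $\Mot_\et(k)$. The object $rQ=\fib(\rho(\P^1)\to\rho(\A^1))$ is perfect, by Proposition \ref{prop:rho}. We first prove the counterpart of Proposition \ref{prop:local} for $F$-gauges.

\begin{lemma}\label{lem:residue}
For $X=\Spec R$ smooth over $k$, the pairings $r(\delta_T)$ induce an equivalence
\[
\varinjlim_T\rho(T)\xrightarrow{\ \sim\ }\uHom\bigl(rQ,\rho(X)\{-1\}[-2]\bigr).
\]
\end{lemma}

\begin{proof}
Both sides are bounded below, so by Lemma \ref{lem:nak} we may pass to Hodge fibers. Let $J=\ul{k[z^{\pm1}]}/\ul{k[z]}$. Lemma \ref{lem:coh} for $\cO_{\P^1}(-1)$ gives $J\cong\ul{z^{-1}k[z^{-1}]}\cong P_1/p$. The Hodge fiber of $rQ$ is $J[-1]$ in degree $0$ and $J\,dz[-2]$ in degree $1$.

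It follows that, in degree $q$, each side is an automatic module shifted by $[-q]$. By (c), the value of the left one on $P_d$ is
\[
\Omega^q_R\{z,s\}\oplus\Omega^{q-1}_R\{z,s\}\,dz.
\]
The right one is $\uHom_{\ul k}(J\,dz,\ul{\Omega^q_R})\oplus\uHom_{\ul k}(J,\ul{\Omega^{q-1}_R})$. Its value on $P_d$ is
\[
\Omega^q_R\{z,s\}\oplus\Omega^{q-1}_R\{z,s\},
\]
where a functional $\lambda$ on $J$ is recorded by the series $\sum_{a\geq0}\lambda(z^{-a-1})z^a$.

The map between them is determined by the pairing on values at $P_0$, that is, on ordinary Hodge cohomology. By the definition of $\delta_T$, this pairing is the cup product into cohomology of $T$ with support in $X$, followed by excision and the trace map of $\P^1$, up to a unit of $k$. So it is $(\omega,\xi)\mapsto\mathrm{Res}_{z=0}(\omega\wedge\xi)$, up to a unit. The residue against $z^{-a-1}$, or against $z^{-a-1}dz$, extracts the coefficient of $z^a$. Hence the map is a unit multiple of the identity on each summand.
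\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (3) is Proposition \ref{prop:etale}.

(1) Call a compact object $Z\in\Mot_\et(k)$ \emph{good} if
\[
r\colon\map(Z',Z)\to\map(rZ,rZ')
\]
is an equivalence for every compact $Z'$. Good objects form a thick subcategory closed under twists. It contains $\one$ by Construction \ref{con:r}.

We show by induction on $d$ that $Q^{\otimes d}$ is good. Let $Z$ be any twist of $Q^{\otimes d}$, and assume that it is good. It is admissible by Remark \ref{rem:adm}, and $rZ$ is perfect, hence compact. For $X$ smooth and affine, $r$ gives a commutative square
\[
\begin{array}{ccc}
\varinjlim_T\map(M_\et(T),Z)&\longrightarrow&\map\bigl(M_\et(X)(1)[2],Z\otimes Q\bigr)\\[4pt]
\big\downarrow&&\big\downarrow\\[4pt]
\varinjlim_T\map(rZ,\rho(T))&\longrightarrow&\map\bigl(rZ\otimes rQ,\rho(X)\{-1\}[-2]\bigr).
\end{array}
\]
The top map is an equivalence by Proposition \ref{prop:local}. The bottom map is one by Lemma \ref{lem:residue} and the compactness of $rZ$. The left map is one because $Z$ is good. So the right map is an equivalence for every $X$ and every twist, and $Q^{\otimes(d+1)}$ is good.

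By \eqref{eq:Q}, all $M_\et(\A^d)(i)$ are good. By Proposition \ref{prop:etale}(3), all compact objects are good, and all have perfect image. Thus $r$ is fully faithful on compact objects, its essential image is $\mathcal T$, and $\mathcal T$ consists of perfect objects. By Proposition \ref{prop:gen}, $\mathcal T$ contains all compact objects of $\FGa$. Perfect objects are compact, so $\mathcal T$ is exactly the category of perfect objects.

(2) Let $f\colon S\to\Spec k$ be the structure map. By Proposition \ref{prop:rho}(2), $\rho$ is a symmetric monoidal contravariant functor from $\Sm_S$ to $\rho(S)$-modules. Proceed as in Construction \ref{con:r}, using the base change of the counit $r^*H^\et\to\one$. We obtain a symmetric monoidal contravariant functor $r_S$ on compact objects of $\Mot_\et(S)$, with $r_Sf^*Z\simeq\rho(S)\otimes rZ$.

Let $Z\in\Mot_\et(k)$ be compact and let $X\in\Sm_S$. A map $\alpha\colon M_\et(X)\to Z$ over $k$ is adjoint to the map over $S$ given by the graph $X\to S\times X$ followed by $f^*\alpha$. The functor $r_S$ sends this map to the $\rho(S)$-linear extension of $r\alpha$. So, under the two adjunctions,
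\[
r_S\colon\map_S(M_\et(X),f^*Z)\to\map_{\rho(S)}(\rho(S)\otimes rZ,\rho(X))
\]
is the equivalence of (1). By Proposition \ref{prop:etale}(3), the objects $f^*Z$ generate the compact objects of $\Mot_\et(S)$ as a thick subcategory. Hence $r_S$ is fully faithful. Its essential image is the thick subcategory generated by the $\rho(S)\otimes G$ with $G$ perfect, and this consists of all compact $\rho(S)$-modules.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
(1) By Proposition \ref{prop:etale}(2) we have $A\simeq A\otimes_HH^\et$. Apply Proposition \ref{prop:local} to $E=H^\et(i+1)[i+1]$. The composite of $\delta_T$ with the projection $T\to X$ is $1\otimes\eta$. So \eqref{eq:Q} gives
\[
\map(M(\Spec R),A(i)[i])\simeq\cofib\bigl(R\Gamma_\et(R,\nu(i+1))\to R\Gamma_\et(R\{z\},\nu(i+1))\bigr).
\]
The map on the right is split by $z\mapsto0$. Its cofiber is concentrated in degree $0$, by Theorem \ref{thm:CMM} and induction on $n$. For $i=0$, use $\nu(1)=\G_m/p^n$ and $\Pic(R\{z\})=\Pic(R)$. For $R=\F_p$ and $n=1$, the group consists of the algebraic forms $\sum_{m\geq1}a_mz^m\,dz/z$ fixed by the Cartier operator. Christol's theorem \cite{Chr} gives the stated description.

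(2) Dualizable objects are compact, because the unit is compact. So we may work in $\FGa$. Let $G$ be dualizable, and let $G'$ be the cofiber of $\iota\ev G\to G$. Then $G'$ is dualizable and $\ev G'=0$. As $\ev$ is symmetric monoidal,
\[
\map(G',G')=\map_{\FGa}(\one,G'\otimes G'^\vee)=\map_{\FG}(\one,\ev G'\otimes\ev G'^\vee)=0.
\]
So $G'=0$, and $\iota$ identifies the dualizable objects of $\FG$ and $\FGa$. The dualizable objects of $\FG$ are the perfect ones. By Proposition \ref{prop:gen}, they form the thick subcategory generated by $\one$ and the $K\{i\}$. By Lemma \ref{lem:K}, this is also generated by the twists of $\rho(\mathsf E\times\mathsf E)$.

(3) Let $\psi$ be the $k$-linear endomorphism of $xk[x]$ which sends $x^{pa}$ to $x^a$ and the other monomials to zero. Its generating series is rational, so it is automatic. It is locally nilpotent, so $1-\psi$ is bijective. Applying the inverse of $1-\psi$ to the coefficients of $xs/(1-xs)$ gives
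\[
g=\sum_{m\geq0}\frac{xs^{p^m}}{1-xs^{p^m}}.
\]
As a function of $x$, this is meromorphic on the analytic affine line over $k((s))$, with a pole at each point $x=s^{-p^m}$. If $g$ satisfied a polynomial equation over $k[x,s]$, the leading coefficient would vanish at all these points. So $g$ is transcendental, and $g\notin k[x]\{s\}$.

Thus the cofiber $G_0$ of $1-\psi$ on $\ul{xk[x]}\cong P_1/p$ is nonzero, while $G_0(P_0)=0$. Regard $G_0$ as an integral gauge through $B\to k$, and put $G=G_0\otimes_\Z\Lambda$. Then $G$ is the cofiber of an endomorphism of $K\otimes P_1$. So it is a nonzero perfect $F$-gauge with $\ev G=0$.

By Theorem \ref{thm:main}, $G=rZ$ for a nonzero compact object $Z\in\Mot_\et(k)$, and $L_{\A^1}Z=0$. The subcategory $\Mot_\et(k)$ is generated by the objects $A\otimes M(X)(i)$, which are compact in $\Mot(k)$. Hence $Z$ is compact in $\Mot(k)$. Its crystalline, de Rham, Hodge and syntomic cohomology are computed from the ordinary $F$-gauge $\ev rZ$, which is zero.
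\end{proof}

\end{document}
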